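\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{modelsituation}{Model Situation}

\newcommand{\co}{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Cent}{Cent}
\DeclareMathOperator{\Lk}{Lk}

\newcommand{\hexpic}[5]{%
  \foreach \e in {-1,1}{
    \begin{scope}[xscale=\e]
      \fill[gray!30] (1.732,0)--(#2,#3)--(0,#1)--(#4,#5)--cycle;
      \draw (0,2)--(1.732,1)--(1.732,-1)--(0,-2);
      \draw (1.732,0)--(#2,#3)--(0,#1)--(#4,#5)--cycle;
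      \draw (#2,#3)--(#4,#5);
      \draw (1.732,1)--(#2,#3)--(0.866,1.5)--(0,1)--(#2,#3);
      \draw (1.732,-1)--(#4,#5)--(0.866,-1.5)--(0,-1)--(#4,#5);
      \draw[very thick] (1.732,0)--(0,#1);
    \end{scope}}
  \draw (0,2)--(0,-2);}

\begin{document}

\title[Distorted centralizers and semihyperbolicity]{Distorted centralizers and the quasi-isometry problem for semihyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We construct a $2$-dimensional CAT(0) group with an automorphism of order two whose fixed subgroup is distorted. The resulting index two extension is not semihyperbolic.

  We also construct a torsion-free group which has the same Cayley graph as a CAT(0) group, but is not commensurable to any semihyperbolic group. Thus semihyperbolicity is not a quasi-isometry invariant, even up to finite index.
\end{abstract}

\maketitle

\section*{Introduction}

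This paper starts from an idea of Brady, Clay and Dani \cite{BrCD}. They build a non-positively curved complex with a symmetry of finite order, and adjoin the symmetry to the fundamental group. They then control its centralizer by restricting a real-valued function to its fixed set. We apply this scheme to a symmetry which is not an isometry, in order to settle a question about semihyperbolic groups.

Alonso and Bridson \cite{AB} call a finitely generated group \emph{weakly semihyperbolic} if each pair of its elements can be joined by a uniform quasi-geodesic, in such a way that paths with nearby endpoints synchronously fellow travel. The group is \emph{semihyperbolic} if the paths can be chosen equivariantly. CAT(0) groups and biautomatic groups are semihyperbolic, and equivariance is what gives control over their centralizers and conjugacy problems. The weak notion is a quasi-isometry invariant. Whether semihyperbolicity itself is one is a question as old as the definition (see \cite{AB} and \cite[Chapter III.$\Gamma$.4]{BH}). To our knowledge it has remained open even for finite extensions.

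Several related invariance questions are known to have negative answers. Finite extensions of Helly groups need not be Helly \cite{Hoda}, and the same is true for hierarchically hyperbolic groups \cite{PS}. Biautomaticity is not a quasi-isometry invariant \cite{LM,HV}. However, the counterexamples in these papers are all CAT(0), and so semihyperbolic. Bridson \cite{Bridson03} constructed combable groups which are not bicombable, but his combings are not quasi-geodesic. In the positive direction, finite extensions of centerless CAT(0) Leary--Minasyan groups were recently shown to be CAT(0) \cite{AHV}.

In Section~\ref{sec:ext} we produce a group which is not semihyperbolic and has a $2$-dimensional CAT(0) subgroup of index two (Theorem~\ref{thm:ext}). The obstruction is a distorted centralizer, which we detect by the criterion of Section~\ref{sec:cent}. The distortion comes from an involution whose fixed set contains snowflake curves. These curves are generated by a planar pattern described in Section~\ref{sec:hex}.

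In Section~\ref{sec:qi} we show that passing to finite index does not restore invariance. There we produce a torsion-free group which shares a Cayley graph with a CAT(0) group and is not commensurable to a semihyperbolic group (Theorem~\ref{thm:qi}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Detecting distortion in centralizers}\label{sec:cent}

Write $|\cdot|_G$ for word length in a finitely generated group $G$. A finitely generated subgroup is \emph{undistorted} if its inclusion is a quasi-isometric embedding. We use two facts from \cite{AB}; see also \cite[Chapter III.$\Gamma$.4]{BH}.
\begin{itemize}
\item A group acting properly and cocompactly by isometries on a CAT(0) space is semihyperbolic.
\item In a semihyperbolic group, the centralizer of every element is finitely generated and undistorted.
\end{itemize}
The second fact gives the following criterion.

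\begin{proposition}\label{prop:cent}
  Let $G$ be finitely generated, let $g\in G$, and let $\chi\co\Cent_G(g)\to\Z$ be a homomorphism. Suppose that there are non-trivial elements $h_\ell\in\Cent_G(g)$ with
  $$|\chi(h_\ell)|\,/\,|h_\ell|_G\;\longrightarrow\;\infty .$$
  If $G_0\leq G$ has finite index and contains $g$, then $G_0$ is not isomorphic to a finite index subgroup of a semihyperbolic group. In particular, $G$ is not semihyperbolic.
\end{proposition}

\begin{proof}
  Suppose that $G_0$ has finite index in a semihyperbolic group $G_1$. Then $\Cent_{G_1}(g)$ is finitely generated and undistorted in $G_1$. The group $\Cent_{G_0}(g)$ has finite index in both $\Cent_{G_1}(g)$ and $\Cent_G(g)$. It follows that $C=\Cent_G(g)$ is finitely generated and undistorted in $G$. Hence there are constants $c,c'$ with $|\chi(h)|\leq c|h|_C\leq c'|h|_G$ for all $h\in C$, contrary to hypothesis.
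\end{proof}

\begin{remark}
  In \cite[Proposition 1.1]{BrCD} a homomorphism which is too small on a centralizer produces infinitely many conjugacy classes in a subgroup. Here the homomorphism is too large. In both cases it is computed on a fixed set.
\end{remark}

\begin{modelsituation}
  Let $X$ be a finite, connected, aspherical simplicial complex. Let $\sigma$ be a simplicial involution of $X$ which fixes a vertex $o$. After subdividing, the fixed set $\Theta$ is a subcomplex, and we assume that it has dimension at most one. Put $K=\pi_1(X,o)$, and write $\sigma$ also for the induced automorphism of $K$.

  Let $\widetilde\sigma$ be the lift of $\sigma$ to the universal cover $\widetilde X$ which fixes a chosen lift $\widetilde o$ of $o$. By Smith's theorem, the fixed set of an involution of a finite-dimensional contractible complex is acyclic modulo $2$ (see \cite[Section VII.10]{Brown}). So the graph $\Fix(\widetilde\sigma)$ is a tree. Lifts at $\widetilde o$ of paths in $\Theta$ are fixed by $\widetilde\sigma$, so this tree is the universal cover of the component of $\Theta$ containing $o$. Since $\widetilde\sigma(k\widetilde o)=\sigma(k)\widetilde o$, an element $k\in K$ is fixed by $\sigma$ exactly when $k\widetilde o$ lies in the tree. Therefore inclusion induces an isomorphism
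  $$\pi_1(\Theta,o)\;\cong\;H=\{k\in K:\sigma(k)=k\}.$$
  Any map $f\co\Theta\to\R/\Z$ now gives a homomorphism $\chi=f_*\co H\to\Z$. The centralizer of $\sigma$ in $K\rtimes\la\sigma\ra$ is $H\times\la\sigma\ra$, and we extend $\chi$ to it by $\chi(\sigma)=0$. To apply Proposition~\ref{prop:cent}, we need loops in $\Theta$ which have large degree under $f$ and are homotopic in $X$ to short loops.
\end{modelsituation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{A hexagon with a bent axis}\label{sec:hex}

In this section we fit more than $m$ copies of a hexagon along an axis of symmetry of a hexagon which is $m$ times as large. This is possible because the symmetry is not an isometry, and its axis is bent.

\begin{definition}[Hexagons and rings]
  Triangulate the plane by unit equilateral triangles, with a vertex at the origin and with one family of edges vertical. The images of these triangles under $x\mapsto\delta x$ are called \emph{$\delta$-triangles}. The \emph{axis} is the horizontal line through the origin, oriented from left to right. Reflection in it is written $x\mapsto\bar x$.

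  Let $\Omega(r)$ be the regular hexagon of side length $r$ which is centered at the origin and has two vertical sides. It meets the axis in a segment of length $\sqrt3\,r$. If $r$ is an even integer, the ends of this segment are vertices of unit triangles.

  If $r>\delta$ is a multiple of $\delta$, then the region between $\Omega(r)$ and $\Omega(r-\delta)$ is a \emph{ring} of $\delta$-triangles. Each of them has exactly one side on the boundary of the ring. We call the triangle \emph{outward} or \emph{inward} according as this side lies on $\partial\Omega(r)$ or on $\partial\Omega(r-\delta)$. Its other two sides are called \emph{rungs}.
\end{definition}

All triangulations below are edge-to-edge triangulations by Euclidean triangles.

\begin{lemma}\label{lem:hex}
  There exist integers $N>m\geq2$, an even integer $R\geq4$, orientation-preserving isometries $\phi_1,\ldots,\phi_N$ of the plane, a triangulation of
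  $$P\;=\;\Omega(mR)-\bigcup_{i=1}^N\operatorname{int}\phi_i(\Omega(R)),$$
  and an orientation-reversing involution $\varsigma$ of $\Omega(mR)$ with the following properties. We call the triangles of $P$ \emph{tiles}, and the hexagons $\phi_i(\Omega(R))$ \emph{holes}.
  \begin{enumerate}
  \item No tile has an angle greater than $\pi/2$.
  \item The $m$-triangles between $\Omega(mR)$ and $\Omega(m(R-1))$ are tiles. We call this ring the \emph{rim}.
  \item The hexagons $\phi_i(\Omega(R+3))$ lie in $\Omega(m(R-1))$ and have disjoint interiors. The images under $\phi_i$ of the unit triangles between $\Omega(R+3)$ and $\Omega(R)$ are tiles. They form the \emph{collar} of the $i$th hole.
  \item The map $\varsigma$ permutes the tiles and is affine on each of them. It agrees with $x\mapsto\bar x$ on the rim, and $\varsigma(\phi_i(x))=\phi_i(\bar x)$ for $x\in\Omega(R)$.
  \item The fixed set of $\varsigma$ is an arc from the left end to the right end of the axis of $\Omega(mR)$. It crosses each hole along the image under $\phi_i$ of the axis of $\Omega(R)$, in the positive direction.
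  \end{enumerate}
\end{lemma}

\begin{proof}
  The construction depends on positive integers $s,p$ and a number $\rho>1$, which are chosen at the end. Put $R=2s+4$.

  \medskip\noindent
  \textit{Step 1. Refining.}
  We first triangulate $\Omega(R)$. Use unit triangles between $\Omega(R)$ and $\Omega(R-1)$. Put $r_0=R-1$ and $r_{i+1}=r_i-2^{-i}$. Then $r_i$ is a multiple of $2^{-i}$, and $r_i>R-3>2s$. For $0\leq i<p$, take the ring of $2^{-i}$-triangles between $\Omega(r_i)$ and $\Omega(r_{i+1})$. Bisect each of its inward triangles by the altitude to the side on $\partial\Omega(r_{i+1})$, so that the edges on $\partial\Omega(r_{i+1})$ have length $2^{-i-1}$. Finally, fill $\Omega(r_p)$ with $2^{-p}$-triangles. This triangulation is invariant under $x\mapsto\bar x$ and has no obtuse angles.

  \medskip\noindent
  \textit{Step 2. Bending.}
  The hexagon $\Omega(2s)$ is a union of twenty-four $s$-triangles. Four of them are crossed by the axis. These form two rhombi $Q_\pm$, whose long diagonals join the origin to the points $(\pm\sqrt3\,s,0)$.

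  Define a map $\Psi$ on $\Omega(2s)$, affine on each $s$-triangle, as follows (see Figure~\ref{fig:bend}). On $Q_\pm$ it is the orientation-preserving similarity which fixes $(\pm\sqrt3\,s,0)$ and sends the origin to $\bigl(0,\sqrt3\,s\sqrt{\rho^2-1}\bigr)$. This similarity has ratio $\rho$. All vertices of $s$-triangles which do not belong to $Q_\pm$ are fixed.

  \begin{figure}[ht]
    \centering
    \begin{tikzpicture}[scale=1.1]
      \hexpic{0}{0.866}{0.5}{0.866}{-0.5}
      \draw[->] (2.1,0)--(2.9,0) node[midway,above]{$\Psi$};
      \begin{scope}[xshift=5cm]
        \hexpic{0.25}{0.938}{0.625}{0.794}{-0.375}
      \end{scope}
    \end{tikzpicture}
    \caption{The map $\Psi$ on $\Omega(2s)$. The rhombi $Q_\pm$ are shaded.}\label{fig:bend}
  \end{figure}

  The map $\Psi$ is the identity on $\partial\Omega(2s)$, and it tends to the identity as $\rho\to1$. So there is $\rho_0>1$ such that, for $1<\rho\leq\rho_0$, it is a homeomorphism of $\Omega(2s)$ taking every $s$-triangle to an acute triangle. Changing $s$ only rescales the picture, so $\rho_0$ does not depend on $s$. Extend $\Psi$ by the identity to $\Omega(R)$. Each $2^{-p}$-triangle in $\Omega(2s)$ lies in an $s$-triangle and has the same side directions, so its image is also acute.

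  \medskip\noindent
  \textit{Step 3. The holes.}
  Put $d=\sqrt3\,(R+3)2^{-p}$. Let $z_1,\ldots,z_N$ be the points $(\pm jd,0)$ with $1\leq j\leq\lfloor\sqrt3\,s/d\rfloor-1$. They are vertices of $2^{-p}$-triangles, and
  $$N\;\geq\;\frac{2s}{2s+7}\,2^p-4 .$$
  The hexagons $z_i+2^{-p}\Omega(R+3)$ have inradius $d/2$ and have disjoint interiors. Each lies in $Q_+$ or $Q_-$, because $z_i$ is at distance at least $d$ from both tips of its rhombus, and hence at least $d/2$ from the lines containing the sides.

  Choose $q$ with $\rho=2^q/(2^q-1)\leq\rho_0$. Next choose $s$ with $2s\rho>2s+7$. For $p\geq q$ the number $m=2^p/\rho$ is an integer, and
  $$\frac Nm\;\geq\;\frac{2s\rho}{2s+7}-\frac4m .$$
  Fix $p$ so large that $N>m\geq2$.

  Let $\Phi(x)=m\Psi(x)$. Since $m\rho2^{-p}=1$, the map $x\mapsto\Phi(z_i+2^{-p}x)$ agrees on $\Omega(R+3)$ with an orientation-preserving isometry $\phi_i$. Take as tiles the images under $\Phi$ of the triangles of Step~1 which lie outside the hexagons $z_i+2^{-p}\Omega(R)$. Define $\varsigma$ by $\varsigma(\Phi(x))=\Phi(\bar x)$. Properties (1)--(5) now hold by construction.
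\end{proof}

To check the link condition in the next section we need one more planar fact. The \emph{medial graph} of a triangulation has a vertex at the midpoint of each edge. For each corner of each triangle, it has an edge joining the midpoints of the two sides at that corner. We draw this edge as a straight segment, but we declare its \emph{length} to be the angle of the corner.

\begin{lemma}\label{lem:turn}
  Let $c$ be an embedded cycle in the medial graph of a triangulated planar region. If $c$ has at most one edge in each triangle, then its length is at least $2\pi$.
\end{lemma}

\begin{proof}
  The cycle $c$ is a simple closed polygon which crosses the edges of the triangulation transversely. At a point $x$ on an edge of $c$, consider the line through $x$ and the vertex of the corresponding corner. Orient this line towards the outside of $c$. This defines a continuous field of directions along $c$, everywhere transverse to $c$. So it turns through a total angle of $\pm2\pi$. Along each edge of $c$ it turns, one way or the other, through the angle of the corner.
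\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Finite extensions of CAT(0) groups}\label{sec:ext}

We now turn the pattern $P$ into a complex by replacing each tile with a flat torus. The use of one torus for each triangle comes from the level sets of Bestvina and Brady \cite{BeBr} and the presentations of Dicks and Leary \cite{DL}. Filling a loop at a single scale is reminiscent of Leary's groups \cite{Leary}. Self-similar diagrams were used to produce distortion by Brady and Bridson \cite{BB}, and in CAT(0) groups by Brady and Forester \cite{BF}. The analytic model for our involution is Ahlfors' bi-Lipschitz reflection across a quasicircle \cite{Ahlfors}.

\begin{theorem}\label{thm:ext}
  There is a finite, locally CAT(0), piecewise Euclidean $2$-complex whose fundamental group $K$ has an automorphism $\sigma$ of order two with the following property. The fixed subgroup $H$ of $\sigma$ is a finitely generated free group, and there are a homomorphism $\chi\co H\to\Z$, elements $h_\ell\in H$, and constants $C>0$ and $N>m\geq2$ such that
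  \begin{equation}\label{eq:dist}
    \chi(h_\ell)=N^\ell\qquad\text{and}\qquad|h_\ell|_K\leq Cm^\ell\qquad(\ell\geq0).
  \end{equation}
  Consequently, neither $K\rtimes_\sigma\Z/2$ nor the torsion-free group $K\rtimes_\sigma\Z$ is semihyperbolic, although each has a CAT(0) subgroup of index two.
\end{theorem}

\begin{proof}
  Fix the data of Lemma~\ref{lem:hex}. We build a complex $X$ in Step~1 and check the link condition in Steps~2 and~3. The involution is defined in Step~4, and the elements $h_\ell$ are found in Step~5.

  \medskip\noindent
  \textit{Step 1. The complex $X$.}
  For a tile $\tau$, let $\Lambda_\tau$ be the lattice of translations generated by the side vectors of $\tau$. If $\tau$ is an outward tile of the rim, add one more generator, namely the unit vector along its side on $\partial\Omega(mR)$. Let $T_\tau$ be the flat torus $\R^2/\Lambda_\tau$. The three vertices of $\tau$ project to one point of $T_\tau$, its \emph{base point}. The line through a side of $\tau$ projects to a simple closed geodesic through the base point. This geodesic has the same length as the side, except that a side on $\partial\Omega(mR)$ gives a geodesic of length $1$.

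  Form $X_0$ from the tori $T_\tau$ by the following identifications.
  \begin{itemize}
  \item If two tiles share a side, identify the two corresponding geodesics, using the line through that side.
  \item For each unit edge $e$ of $\partial\Omega(R)$, identify the $N+1$ geodesics of length $1$ which correspond to the sides $me,\phi_1(e),\ldots,\phi_N(e)$. Use the isometries which preserve base points and the orientations coming from $e$.
  \end{itemize}
  We call the resulting circles \emph{seams}. All the base points become a single point $o$.

  We determine where seams cross. If $\tau$ is not an outward tile of the rim, then any two of its side vectors form a basis of $\Lambda_\tau$. So its seams meet in $T_\tau$ only at the base point. If $\tau$ is an outward tile of the rim, let $b$ be a unit vector along its boundary side, chosen so that the inward unit vectors along its rungs are $r$ and $r-b$. Then $\Lambda_\tau=\Z b+\Z mr$. The seam in direction $b$ meets the other two only at the base point. Measured from the base point, $tr$ and $t'(r-b)$ agree in $T_\tau$ exactly when $t'\in\Z$ and $t\equiv t'\pmod m$.

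  Thus, for each vertex $w$ on the inner boundary of the rim and each $j\in\{1,\ldots,m-1\}$, there is a point $w_j\in X_0$ at which the seams of all the rungs ending at $w$ cross. It lies at distance $j$ from the outer end of each of these rungs. These points are distinct, and there are no other crossings apart from $o$.

  Next we map the ring of unit triangles between $\Omega(R)$ and $\Omega(R-1)$ into $X_0$. Let $\delta$ be a triangle of this ring, so that $m\delta$ is a tile of the rim. Choose a vertex $v$ of $\delta$ on $\partial\Omega(R)$, translate $\delta$ so that $v$ goes to $mv$, and project to $T_{m\delta}$. If $\delta$ is outward there are two choices for $v$, but the translations differ by $\pm(m-1)b\in\Lambda_{m\delta}$. The maps agree along rungs, and so define a map $F$ from the ring to $X_0$.

  The map $F$ wraps each edge of $\partial\Omega(R)$ once around its seam. It sends the vertices of $\partial\Omega(R-1)$ to the points $w_1$. It sends each edge of $\partial\Omega(R-1)$ to a unit chord of an inward tile, and this chord meets the seams only at its ends. Let $X$ be obtained from $X_0$ by attaching a copy $D$ of the flat hexagon $\Omega(R-1)$ along $F$. Then $F$ extends to a map
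  $$F\co\Omega(R)\to X .$$

  The seams and chords cut $X$ into finitely many convex polygons, making it a piecewise Euclidean complex with vertices $o$ and $w_j$. Such a complex is locally CAT(0) provided that no vertex link contains an embedded cycle of length less than $2\pi$ \cite[Chapter II.5]{BH}.

  \medskip\noindent
  \textit{Step 2. The link of $o$.}
  The link $\Lk(o)$ has two vertices for each seam. Each tile contributes a circle of length $2\pi$, made of six arcs: two antipodal arcs of length $\theta$ for each corner of angle $\theta$. Reversing directions is a free involution of $\Lk(o)$. Let $\Gamma$ be the quotient graph. It is obtained from the medial graph of $P$ by identifying the midpoints of $me,\phi_1(e),\ldots,\phi_N(e)$ for each $e$. Call the resulting vertices \emph{boundary vertices}. Each tile gives a $3$-cycle in $\Gamma$ of length $\pi$, which does not lift to a closed loop in $\Lk(o)$.

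  \smallskip\noindent
  {\bf Claim.} Every other embedded cycle $c$ in $\Gamma$ has length at least $2\pi$.
  \smallskip

  Suppose that $c$ is shorter than $2\pi$. If $c$ contains two edges from one tile, they are consecutive, and we replace them by the third edge of that tile. This does not increase the length, because the tile has no obtuse angle. So we may assume that $c$ has at most one edge in each tile.

  By Lemma~\ref{lem:turn}, the cycle $c$ must pass through a boundary vertex. Cut it at all its boundary vertices. The pieces are arcs in the medial graph of $P$ with both ends on $\partial P$. We make three observations about these arcs.

  \begin{enumerate}
  \item[(a)] \emph{No arc joins two different components of $\partial P$.} Such an arc would have an end on a hole, and so would cross the collar of that hole. The function $x\mapsto\min\{r:x\in\Omega(r)\}$ changes by at most $1/2$ along an edge of the medial graph of the unit triangles. So the arc would contain at least six edges of length $\pi/3$.
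  \item[(b)] \emph{At most one arc has its ends on a hole.} The first and last edges of such an arc lie in different tiles, each with a side on that hole. Two such tiles never share a side. So the arc has at least three edges in the collar, and has length at least $\pi$.
  \item[(c)] \emph{At each boundary vertex of $c$, the two arc ends lie on different components of $\partial P$.} Otherwise the two edges of $c$ at this vertex would lie in the same tile.
  \end{enumerate}

  It follows that $c$ consists of exactly two arcs. One joins the midpoints of sides $\phi_i(e)$ and $\phi_i(e')$ of a hole, and the other joins the midpoints of $me'$ and $me$. Insert the scaled copy $\phi_i(\frac1mP)$ of $P$ into the $i$th hole, and draw the second arc in this copy. We obtain a triangulated planar region in which the two arcs form an embedded cycle, of the same length as $c$, with at most one edge in each triangle. This contradicts Lemma~\ref{lem:turn} and proves the claim.

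  Now an embedded cycle in $\Lk(o)$ projects to an immersed loop in $\Gamma$ of the same length. If this loop is embedded, then it is not the $3$-cycle of a tile, and the claim applies. Otherwise it splits at a repeated vertex into two closed paths without backtracking. Each of these contains an embedded cycle, and so has length at least $\pi$. In both cases the total length is at least $2\pi$.

  \medskip\noindent
  \textit{Step 3. The link of $w_j$.}
  Let $\tau_0,\ldots,\tau_k$ be the tiles of the rim which contain $w$, in order. The first and last are inward, and the others are outward. We have $k=3$ if $w$ is a corner of $\Omega(m(R-1))$, and $k=2$ otherwise.

  The link of $w_j$ in $X_0$ is a chain of $k+1$ circles of length $2\pi$, one for each $\tau_i$. Consecutive circles are glued at the two antipodal directions of their common rung. The chain maps to the circle of directions in the plane, isometrically on each circle. Hence each of these antipodal pairs is at distance $\pi$ in the chain. An embedded cycle which is not one of the circles passes through both points of such a pair, and so has length at least $2\pi$.

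  When $j=1$, the cell $D$ adds one more arc. Its length is $\pi$ if $k=2$, and $2\pi/3$ if $k=3$. It joins the direction of a chord in the first circle to the direction of a chord in the last circle. In each of the end circles, the chord direction is at distance at least $\pi/3$ from the rung directions. In each middle circle, directions of different rungs are at distance at least $\pi/3$. So a path in the chain between the ends of the new arc has length at least $(k+1)\pi/3$. Every embedded cycle through the new arc therefore has length at least $2\pi$.

  Thus $X$ is locally CAT(0). In particular it is aspherical, and $K=\pi_1(X,o)$ is a torsion-free CAT(0) group.

  \medskip\noindent
  \textit{Step 4. The involution.}
  The restriction of $\varsigma$ to a tile $\tau$ extends to an affine map of the plane whose linear part takes $\Lambda_\tau$ to $\Lambda_{\varsigma(\tau)}$. It induces an affine isomorphism $T_\tau\to T_{\varsigma(\tau)}$. These isomorphisms respect the identifications of Step~1. This is clear for common sides of tiles. For boundary sides it holds because $\varsigma(me)=m\bar e$ and $\varsigma(\phi_i(e))=\phi_i(\bar e)$. We obtain an involution $\sigma$ of $X_0$.

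  Since $\varsigma$ is the reflection on the rim, we have $\sigma(F(x))=F(\bar x)$ on the ring between $\Omega(R)$ and $\Omega(R-1)$. So $\sigma$ extends to $X$ by the reflection of $D$. It fixes $o$, permutes the cells of $X$, and is affine on each cell. Hence it is simplicial on a suitable barycentric subdivision.

  The map $\sigma$ reverses the orientation of $D$ and of each torus which it preserves. So its fixed set $\Theta$ is a finite graph, and the Model Situation of Section~\ref{sec:cent} applies. In particular $H\cong\pi_1(\Theta,o)$ is free of finite rank. The graph $\Theta$ meets $D$ in its axis. Let $f\co\Theta\to\R/\Z$ wrap this segment once around the circle in the positive direction, and send the rest of $\Theta$ to $0$. Put $\chi=f_*$.

  \medskip\noindent
  \textit{Step 5. The snowflake loops.}
  For an integer $n\geq1$, let $\omega_n\co\partial\Omega(R)\to X$ wrap each unit edge $n$ times around its seam. Let $u_n$ be the restriction of $\omega_n$ to the upper half of $\partial\Omega(R)$, traversed from left to right. Since $R$ is even, $u_n$ is a loop based at $o$. It is a product of $3Rn$ seams, so there is a constant $C$ with
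  \begin{equation}\label{eq:short}
    \bigl|[u_n]\bigr|_K\;\leq\;Cn .
  \end{equation}

  Define $\pi_n\co P\to X_0$ as follows. On a tile $\tau$ with a vertex $x$, apply the dilation $y\mapsto x+n(y-x)$ and project to $T_\tau$. The result does not depend on $x$, because differences of vertices lie in $\Lambda_\tau$. These maps agree on common sides and send all vertices to $o$. They satisfy $\pi_n\circ\varsigma=\sigma\circ\pi_n$, and
  \begin{equation}\label{eq:bdry}
    \pi_n(my)=\omega_{mn}(y),\qquad\pi_n(\phi_i(y))=\omega_n(y)\qquad\text{for }y\in\partial\Omega(R).
  \end{equation}

  The holes cut the fixed arc of $\varsigma$ into $N+1$ subarcs lying in $P$, whose ends are vertices. Their images under $\pi_n$ are loops $\alpha_0,\ldots,\alpha_N$ in $\Theta\cap X_0$, and so $\chi(\alpha_i)=0$. The part of $P$ above the fixed arc is a disk. Its boundary consists of the upper half of $\partial\Omega(mR)$, these subarcs, and the upper halves of the boundaries of the holes. Apply $\pi_n$ to this disk. By \eqref{eq:bdry} and Lemma~\ref{lem:hex}(5), we obtain the relation
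  \begin{equation}\label{eq:rec}
    [u_{mn}]\;=\;[\alpha_0]\,[u_n]\,[\alpha_1]\,[u_n]\cdots[u_n]\,[\alpha_N]
  \end{equation}
  in $K$, in which $[u_n]$ occurs $N$ times.

  Put $h_\ell=[u_{m^\ell}]$. The map $F$ gives a homotopy from $u_1$ to the image of the axis of $\Omega(R)$. This image is a loop in $\Theta$ which crosses $D$ once, positively. So $h_0\in H$ and $\chi(h_0)=1$. By \eqref{eq:rec} and induction, $h_\ell\in H$ and $\chi(h_\ell)=N^\ell$ for all $\ell$. Together with \eqref{eq:short}, this proves \eqref{eq:dist}. Since $N>m$, the subgroup $H$ is distorted in $K$. In particular $H\neq K$, so $\sigma$ has order exactly two.

  Finally, let $t$ generate the cyclic factor of $K\rtimes_\sigma\Z/2$ or of $K\rtimes_\sigma\Z$. In either group the centralizer of $t$ is $H\times\la t\ra$. Extend $\chi$ by $\chi(t)=0$. Then \eqref{eq:dist} and Proposition~\ref{prop:cent} show that the group is not semihyperbolic. The index two subgroups are $K$ and $K\times\la t^2\ra$ respectively, and both are CAT(0) groups.
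\end{proof}

\begin{remark}
  By \eqref{eq:dist}, the distortion of $H$ in $K$ is at least $n^\alpha$, where $\alpha=\log N/\log m>1$. The involution $\sigma$ fails to be an isometry only on the tori of the tiles which were deformed by $\Psi$. This small failure is repeated at each scale $m^\ell$, and the gains in length multiply.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Quasi-isometries and commensurability}\label{sec:qi}

The groups of Theorem~\ref{thm:ext} become semihyperbolic on passing to a subgroup of index two. In this section we prevent this by forcing the element $t$ to lie in every subgroup of finite index. We use the theorem of Burger and Mozes \cite{BM} that there is a finite, locally CAT(0) square complex whose fundamental group $B$ is infinite and simple.

\begin{theorem}\label{thm:qi}
  There exist torsion-free, finitely presented groups $E$ and $E'$ with isomorphic Cayley graphs (for suitable finite generating sets) such that $E'$ is a CAT(0) group and $E$ is not commensurable to any semihyperbolic group.
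\end{theorem}

\begin{proof}
  Take $K$ and $\sigma$ from Theorem~\ref{thm:ext}, and fix a non-trivial element $\gamma\in B$. It has infinite order. With $t$ of infinite order, put
  $$A=K\rtimes_\sigma\la t\ra,\qquad A'=K\times\la t\ra,\qquad E=A*_{t=\gamma}B,\qquad E'=A'*_{t=\gamma}B .$$
  These groups are torsion-free and finitely presented.

  \medskip\noindent
  \textit{Step 1. The group $E'$ is CAT(0).}
  Represent $\gamma$ by a closed geodesic in the square complex of $B$. Let $S^1$ be a circle of the same length. Join this geodesic to $\{o\}\times S^1\subset X\times S^1$ by a flat cylinder. The result is a compact, locally CAT(0) space \cite[Chapter II.11]{BH} with fundamental group $E'$.

  \medskip\noindent
  \textit{Step 2. The Cayley graphs.}
  Choose a finite, symmetric, $\sigma$-invariant generating set $S$ of $K$. Choose a finite symmetric generating set $S_B$ of $B$ which contains $\gamma$. For $k\in K$ and $x\in S$ we have $kt^nx=k\sigma^n(x)t^n$ in $A$. So the bijection $kt^n\mapsto(k,t^n)$ is an isomorphism between the Cayley graphs of $A$ and $A'$ with respect to $S\cup\{t^{\pm1}\}$. It preserves the oriented edges labeled $t$. We call the lines formed by these edges \emph{$t$-lines}.

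  The Cayley graph of $E$ with respect to $S\cup S_B$ is a union of copies of the Cayley graphs of $A$ and $B$, indexed by the vertices of the Bass--Serre tree. Each $t$-line lies in one copy of each kind, and the copies are glued along these lines according to the edges of the tree. The same description holds for $E'$.

  Consider a copy in $E$, a copy of the corresponding kind in $E'$, and an orientation-preserving isomorphism from a $t$-line of the first to a $t$-line of the second. By vertex transitivity and the isomorphism above, it extends to an isomorphism of the two copies which preserves oriented $t$-edges. Starting from one $t$-line and working outwards through the Bass--Serre tree, we obtain an isomorphism between the Cayley graphs of $E$ and $E'$.

  \medskip\noindent
  \textit{Step 3. The centralizer of $t$.}
  We show that $\Cent_E(t)$ lies in the subgroup
  $$L\;=\;(H\times\la t\ra)*_{t=\gamma}B$$
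  of $E$. Let $g\in\Cent_E(t)$. We may assume that $g\notin\la t\ra$, and write $g=g_1\cdots g_k$ with the $g_i$ alternately in $A-\la t\ra$ and $B-\la t\ra$. The element $t$ fixes the base edge of the Bass--Serre tree and its translate by $g$. So it fixes all the edges between them. Hence there are integers $n_0=1,n_1,\ldots,n_k$ with
  $$g_i^{-1}\,t^{n_{i-1}}\,g_i\;=\;t^{n_i}\qquad(1\leq i\leq k).$$
  If $g_i\in B$, then $|n_i|=|n_{i-1}|$, since conjugation preserves translation length in the CAT(0) group $B$. If $g_i\in A$, then $n_i=n_{i-1}$, as one sees by projecting $A$ to $\la t\ra$. Thus every $n_i$ equals $\pm1$. So every $g_i$ which lies in $A$ belongs to $\Cent_A(t)=H\times\la t\ra$, and $g\in L$.

  Extend $\chi$ from $H$ to $L$ by sending $t$ and $B$ to $0$, and restrict it to $\Cent_E(t)$. By \eqref{eq:dist}, the elements $h_\ell$ satisfy the hypothesis of Proposition~\ref{prop:cent} for $t\in E$.

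  The infinite simple group $B$ has no proper subgroup of finite index. So every finite index subgroup of $E$ contains $B$, and hence contains $t$. By Proposition~\ref{prop:cent}, no finite index subgroup of $E$ is isomorphic to a finite index subgroup of a semihyperbolic group.
\end{proof}

\begin{remark}
  The centralizer in Theorem~\ref{thm:ext} is distorted, but it is finitely presented. We do not know whether a finite extension of a CAT(0) group can have infinitely many conjugacy classes of finite subgroups, as do the groups in \cite{BrCD} and \cite{LN}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
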